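\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\mcl}{\mathcal}
\newcommand{\op}{o_{\P}}
\newcommand{\bPhi}{\overline{\Phi}}

\begin{document}

\title[Uniqueness of local limits]{Uniqueness of local limits for antiferromagnets and their ground states on sparse random graphs}
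\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The free energy of the hard-core model, of the antiferromagnetic Potts model and of the Ising spin glass on a sparse random graph is known to converge at every temperature. Whether a typical configuration also converges, in the sense of its local statistics, has been understood mainly in regimes of correlation decay or replica symmetry.

We prove this convergence at every positive temperature, on random regular graphs, Erd\H{o}s--R\'enyi graphs and configuration models, with no perturbation of the Hamiltonian. In particular, these models have no first-order phase transition. At zero temperature we show that, for non-atomic square-integrable weights and every average degree, all near-optimal solutions of the maximum weight independent set problem have the same deterministic local limit. The same is true for weighted maximum cuts and for spin glass ground states.

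The proof adapts the argument by which Chen and Issa obtained the uniqueness of Parisi measures. We show that an enriched free energy is differentiable, and the envelope theorem identifies the local limit with its derivative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preamble}
For each $n$, let $(d_v)_{v\in[n]}$ be a degree sequence with even sum. We assume throughout that
\begin{equation}\label{e.degrees}
\frac1n\sum_{v}\delta_{d_v}\to\nu \qquad\text{and}\qquad \sum_v d_v^2=O(n),
\end{equation}
where $\nu$ is a probability measure with positive mean. Let $G_n$ be the configuration model: the vertex $v$ receives $d_v$ half-edges, and the half-edges are paired by a uniform perfect matching. Random regular graphs and Erd\H{o}s--R\'enyi graphs are covered by Remark~\ref{r.simple} below.

Let $\Omega$ be a finite set of spins. We attach to the vertices i.i.d.\ square-integrable vectors $b_v\in\R^\Omega$ and, independently, to the edges i.i.d.\ symmetric matrices $J_e$ indexed by $\Omega$. These are called \emph{marks}, and they are allowed to be deterministic. The Hamiltonian is
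\begin{equation}\label{e.H}
H_n(\si)=\sum_{v}b_v(\si_v)+\sum_{e=vw}J_e(\si_v,\si_w),\qquad \si\in\Omega^n.
\end{equation}
For a function $H$ on a finite set, with values in $\R\cup\{-\infty\}$ and not identically $-\infty$, we write
\begin{equation*}
F_\beta(H)=\frac1\beta\log\sum_\si e^{\beta H(\si)}\quad(0<\beta<\infty),\qquad F_\infty(H)=\max_\si H(\si).
\end{equation*}
For $\beta<\infty$, the Gibbs measure $\mcl G_n$ is the probability measure proportional to $e^{\beta H_n}$. The interaction will always be of one of the following kinds.
\begin{itemize}
\item[(HC)] \emph{Hard-core model.} $\Omega=\{0,1\}$, $J(1,1)=-\infty$, and the other entries of $J$ vanish.
\item[(P)] \emph{Antiferromagnetic Potts model.} $J(a,a')=-g\1_{a=a'}$, where $g\ge0$ is square-integrable.
\item[(SG)] \emph{Ising spin glass.} $\Omega=\{-1,1\}$ and $J(a,a')=gaa'$, where $g$ is symmetric and square-integrable.
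\item[(AF)] \emph{General antiferromagnet}, as in \cite{GSV}. Here $\beta<\infty$, $J$ is deterministic and finite, and the matrix $(e^{\beta J(a,a')})$ has exactly one positive eigenvalue.
\end{itemize}
At $\beta=\infty$, the model (HC) is the maximum weight independent set problem, and (P) with two spins and $b=0$ is the weighted maximum cut problem.

\begin{definition}[Local statistics]
The \emph{ball} of radius $r$ at $v$ is the subgraph induced by the vertices within distance $r$ of $v$. It is rooted at $v$, and each vertex is labelled by its degree in $G_n$. Its \emph{type} is its isomorphism class. A \emph{test function} of radius $r$ is a bounded, measurable, isomorphism-invariant function $\ph(G_n,v,\si)$ of this ball and of the marks and spins it carries. We set
\begin{equation*}
L_n(\ph,\si)=\frac1n\sum_v\ph(G_n,v,\si).
\end{equation*}
\end{definition}

A random configuration $\si$ converges locally in probability when $L_n(\ph,\si)$ converges in probability to a constant for every $\ph$. The graph itself converges in this sense to the unimodular Galton--Watson tree with degree law $\nu$ \cite[Chapter~4]{vdH}, and so does the graph with i.i.d.\ marks. The problem studied here is whether a sample of $\mcl G_n$, or a maximizer of $H_n$, converges as well.

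The answer is positive when correlations on the tree decay, as for the hard-core model below the uniqueness threshold \cite{Weitz}. Local limits are also known for the ferromagnetic Ising model \cite{MMS}, and in regimes accessible to the second moment method; see \cite{CEJ} for colorings below condensation and \cite{Shriver} for Ising and Potts models. For optimization problems, the question belongs to the objective method of Aldous and Steele \cite{AS}. Gamarnik, Nowicki and Swirszcz \cite{GNS} carried out this method for independent sets with exponential weights, on $d$-regular graphs with $d\le4$ and on $G(n,d/n)$ with $d\le2e$. They also showed that the correlation decay on which their proof rests fails for larger $d$.

At low temperature, replica symmetry is expected to break; see \cite{BKZZ} for the predicted phase diagram of the hard-core model. The interpolation method \cite{GT,FL} still gives the convergence of the free energy and of the optimal value, as shown by Bayati, Gamarnik and Tetali \cite{BGT} and by Salez \cite{Salez}. Coja-Oghlan and Perkins \cite{CP} obtained a variational formula and a decomposition of the Gibbs measure into Bethe states. The M\'ezard--Parisi formula has recently been proved for several diluted models \cite{OAI,PanMP,PanPotts}. The convergence of the free energy implies that the energy converges outside a countable set of temperatures. It does not exclude jumps at the remaining temperatures, and it does not determine the statistics of larger balls. To our knowledge, both questions were open for the models above, already for the hard-core model on a random regular graph. For fully connected even $p$-spin models, the related question of the unperturbed overlap law was settled in \cite{AL}.

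\subsection{Main results}
We write $\op(1)$ for a quantity that tends to $0$ in probability, and $\mathrm{Ent}$ for the Shannon entropy. Recall the Gibbs variational principle
\begin{equation}\label{e.gibbs}
F_\beta(H_n)=\max_\pi\left\{\pi(H_n)+\beta^{-1}\mathrm{Ent}(\pi)\right\},
\end{equation}
where $\pi$ ranges over the probability measures on $\Omega^n$.

\begin{theorem}[Uniqueness of the local limit]\label{t.positive}
Let $\beta<\infty$, and let the interaction be of kind {\rm(HC)}, {\rm(P)}, {\rm(SG)} or {\rm(AF)}. There is a probability measure $\mu_\beta$ on rooted trees with marks and spins, depending only on $\nu$, $\beta$ and the laws of the marks, with the following property. For every test function $\ph$ and every $\delta>0$, there is $c>0$ such that, with probability tending to one,
\begin{equation}\label{e.main}
\mcl G_n\big(|L_n(\ph,\si)-\mu_\beta(\ph)|>\delta\big)\le e^{-cn}.
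\end{equation}
Moreover, if the random measures $\pi_n$ attain the maximum in \eqref{e.gibbs} up to $\op(n)$, then $\pi_n(|L_n(\ph,\si)-\mu_\beta(\ph)|>\delta)=\op(1)$.
\end{theorem}

At zero temperature we assume one of the following two conditions.
\begin{itemize}
\item[(Z1)] The interaction is of kind (HC), (P) or (SG), and $b_v(a)-b_v(a')$ has a non-atomic law whenever $a\ne a'$.
\item[(Z2)] The interaction is of kind (P) or (SG), $|\Omega|=2$, $b=0$, and $g$ has a non-atomic law.
\end{itemize}
Under (Z2), we only consider test functions that are invariant under the exchange of the two spin values. In other words, we record the set of cut edges.

\begin{theorem}[Uniqueness of the local limit of ground states]\label{t.zero}
Assume {\rm(Z1)} or {\rm(Z2)}. There is a probability measure $\mu_\infty$ on rooted trees with marks and spins (with marks and cut edges under {\rm(Z2)}), depending only on $\nu$ and the laws of the marks, with the following property. For every test function $\ph$ and every $\delta>0$, there is $c>0$ such that, with probability tending to one, every $\si\in\Omega^n$ satisfies
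\begin{equation*}
H_n(\si)>\max H_n-cn\quad\Longrightarrow\quad|L_n(\ph,\si)-\mu_\infty(\ph)|\le\delta.
\end{equation*}
\end{theorem}

Thus the maximum weight independent set of \cite{GNS} converges locally for every $d$. We derive three further results. The limit free energy is continuously differentiable in the temperature and the external field (Theorem~\ref{t.C1}). A uniform independent set of any density below the independence ratio converges locally (Corollary~\ref{c.micro}). Finally, $\mu_\beta$ has a limit as $\beta\to\infty$, even for unweighted models (Theorem~\ref{t.cooling}).

Our strategy is taken from Chen and Issa \cite{CI}, who prove the uniqueness of Parisi measures for enriched convex vector spin glasses. They use the differentiability of an enriched free energy, established in \cite{CM}, and the envelope theorem forces every optimizer to be its derivative. Earlier arguments in this spirit appear in \cite{Tal,PanDiff}. Here the variational problem is \eqref{e.gibbs}, and the task is to find an enrichment that sees every local statistic and can be proved differentiable. Adding $hnL_n(\ph,\cdot)$ to $H_n$ destroys the antiferromagnetic structure needed for interpolation. We therefore add $h\ph$ only inside the clusters of a subcritical percolation, so that the interaction between clusters is unchanged. The resulting limit free energy is convex in $h$ and concave in the population of clusters. Together, these two properties rule out a corner at $h=0$.

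We end this subsection with three remarks.

\begin{remark}[Simple graphs]\label{r.simple}
Under \eqref{e.degrees}, the probability that $G_n$ is simple has a positive lower limit \cite{Janson}. Our results therefore hold for a uniform simple graph with the given degrees, and in particular for random regular graphs. Conditionally on its degrees, $G(n,d/n)$ is such a graph. Every subsequence has a further subsequence along which these degrees satisfy \eqref{e.degrees} almost surely, with $\nu$ the Poisson law of mean $d$. Since the limits and the constants $c$ depend on the degrees only through $\nu$, the results also hold for $G(n,d/n)$.
\end{remark}

\begin{remark}[Role of the assumptions]
Theorem~\ref{t.positive} fails for ferromagnets: the Potts model with many colors has a first-order transition on random regular graphs \cite{HJP}. Theorem~\ref{t.zero} fails for constant weights. Indeed, $G(n,d/n)$ has linearly many components that are paths on four vertices, and in each of them a maximum independent set may contain either one or both endpoints.
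\end{remark}

\begin{remark}[Scope]
We characterize $\mu_\beta$ as a derivative, see \eqref{e.mu}, and we do not compute it in closed form. The results concern one configuration. They make no assertion about the overlap of two configurations, or about a uniformly chosen exact maximizer of an unweighted problem.
\end{remark}

\subsection{Organization of the paper}
The enriched free energy is defined in Section~\ref{s.enriched}. Section~\ref{s.concave} establishes its convergence and the concavity property, and Section~\ref{s.diff} its differentiability. Theorems~\ref{t.positive} and~\ref{t.zero} are proved in Section~\ref{s.unique}. Sections~\ref{s.C1} and~\ref{s.cooling} contain the applications. Appendix~\ref{s.interp} gives a proof of the interpolation inequality in the form that we use.

\section{Definition of the enriched free energy}\label{s.enriched}

Fix $\beta\in(0,\infty]$, finite in case (AF), and write $F=F_\beta$. For finite-valued $W$, the map $W\mapsto F(H+W)$ is convex and $1$-Lipschitz for the supremum norm. Also, $F$ is additive over non-interacting systems. For a test function $\ph$, we set
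\begin{equation*}
P_n(\ph)=\frac1nF\big(H_n+nL_n(\ph,\cdot)\big).
\end{equation*}

\begin{definition}[Blocks]
A \emph{block} $B$ is a finite connected multigraph whose vertices may carry additional unmatched half-edges, called \emph{free}. Degrees in $B$ count the free half-edges, and isomorphisms preserve degrees. The size of $B$ is $|B|=\sum_{v\in B}(1+d_v)$. A \emph{potential} on $B$ is a bounded measurable function of the marks and spins of $B$ that is invariant under automorphisms.
\end{definition}

Fix $\eps\in[0,1)$ such that
\begin{equation}\label{e.subcritical}
\eps\sum_kk(k-1)\nu(k)<\sum_kk\nu(k).
\end{equation}
Declare each edge of $G_n$ open with probability $\eps$, independently of everything else. Cutting every closed edge into two free half-edges splits $G_n$ into blocks, which we call \emph{clusters}. The probability of a given outcome of the matching and of the percolation depends only on the number of open edges. Hence, \emph{conditionally on the open edges, the closed edges form a uniform perfect matching of the free half-edges.}

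Choose a potential $U_B$ for each isomorphism class of blocks, with $|U_B|\le K$ for some constant $K$. The \textbf{enriched free energy} is
\begin{equation}\label{e.enriched}
f_n(h)=\frac1nF(H_n+hU),\qquad U=\sum_{C\text{ cluster}}U_C,\qquad h\in\R.
\end{equation}

The potentials we mostly need are the following. Take $\eps>0$. Let $\ph$ be a test function of radius $r$ with $|\ph|\le1$, and let $T$ be a type of ball of radius $r$ that is a tree. We view $T$ as a rooted block, whose free half-edges all lie at depth $r$. We set
\begin{equation}\label{e.U}
U_B(\si)=\sum_{v\in B:\ (B,v)\simeq T}\ph(B,v,\si),
\end{equation}
and we take for $K$ the number of vertices of $T$. Let $\ph_T$ be the product of $\ph$ with the indicator that the ball has type $T$. If $T$ has $j$ edges and $k$ free half-edges, let $\theta_T=\eps^j(1-\eps)^k$.

\begin{lemma}\label{l.jensen}
Let $s_n$ be the fraction of vertices whose ball of radius $r$ is not a tree. For the potentials \eqref{e.U} and every $h\in\R$,
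\begin{equation*}
P_n(\theta_Th\ph_T)\le\E\big[f_n(h)\mid G_n,\text{ marks}\big]+|h|s_n.
\end{equation*}
\end{lemma}

\begin{proof}
Let $v$ be a vertex whose ball is a tree, and let $C$ be its cluster. Since $T$ has no free half-edge at depth less than $r$, we have $(C,v)\simeq T$ exactly when the ball has type $T$, its $j$ edges are open, and the $k$ edges leaving it are closed. The contribution of $v$ to $U(\si)$ therefore has conditional mean $\theta_T\ph_T(G_n,v,\si)$. Every other vertex contributes at most $1$ in absolute value, and $\ph_T$ vanishes there. So the conditional mean of $U$ is within $ns_n$ of $\theta_TnL_n(\ph_T,\cdot)$, uniformly in $\si$. The claim follows from Jensen's inequality.
\end{proof}

\section{Concavity in the population of blocks}\label{s.concave}

Salez \cite{Salez} proved that limit free energies of antiferromagnetic models are concave functions of the degree distribution. In this section we extend his argument from single vertices to blocks that carry arbitrary potentials.

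We first normalize the interaction in case (AF). By the Perron--Frobenius theorem, $e^{\beta J(a,a')}=w(a)w(a')-Q(a,a')$ with $w>0$ and $Q$ positive semi-definite. We set $u=\beta^{-1}\log w$. In the other three cases we set $u=0$. In all cases, let
\begin{equation*}
\widetilde J(a,a')=J(a,a')-u(a)-u(a').
\end{equation*}

Let $\mcl B$ be a countable family of blocks, each equipped with a potential bounded by a common constant $K_0$. The same block may appear several times, with different potentials. For $\rho\in\R^{\mcl B}$, write $\|\rho\|=\sum_B|B||\rho_B|$. Given a finitely supported family $N=(N_B)$ of nonnegative integers, take $N_B$ disjoint copies of each $B$. For a partial matching $m$ of their free half-edges, add the edges of $m$ and give independent marks to all vertices and edges. Let $H_m$ be the sum of the Hamiltonian \eqref{e.H} of this graph, of the potentials of all the blocks, and of $u(\si_x)$ over the half-edges $x$ left unmatched. Here $\si_x$ is the spin at the vertex of $x$. We set
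\begin{equation*}
\Phi(m)=\E F(H_m),
\end{equation*}
and we let $\bPhi(N)$ be the average of $\Phi(m)$ over the matchings that leave at most one half-edge unmatched. For unmatched half-edges $x,y$, possibly equal, let
\begin{equation*}
\Delta_m(x,y)=\E F\big(H_m+\widetilde J(\si_x,\si_y)\big)-\E F(H_m),
\end{equation*}
with $\widetilde J$ independent of $H_m$. When $x\ne y$, this is $\Phi(m\cup\{xy\})-\Phi(m)$. Constants in this section may depend on $\beta$, $K_0$ and the laws of the marks.

\begin{lemma}\label{l.edge}
There is a constant $\kappa$ such that $|\Delta_m|\le\kappa$ for all $N$ and $m$. Moreover,
\begin{equation}\label{e.cnd}
\sum_xz_x=0\quad\Longrightarrow\quad\sum_{x,y}z_xz_y\Delta_m(x,y)\le0.
\end{equation}
\end{lemma}

\begin{proof}
Outside case (HC), we can take $\kappa=\E\max|\widetilde J|$. In case (HC) we have $\Delta_m\le0$. Setting $\si_x$ to $0$ is an at most two-to-one map from the independent sets of the old graph to those of the new one, and it affects one field and one potential. So $\kappa=\E|b_v(1)-b_v(0)|+2K_0+\beta^{-1}\log2$ is suitable.

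We turn to \eqref{e.cnd}. Let $\beta<\infty$, and let $\langle\cdot\rangle$ be the Gibbs average for $H_m$. In cases (HC), (P) and (AF) we have $e^{\beta\widetilde J}=1-R$ with $R$ positive semi-definite. The matrix $A_{xy}=\langle R(\si_x,\si_y)\rangle$ is then positive semi-definite. Its diagonal entries are smaller than $1$; in case (HC), this is because the empty set has positive weight. Hence $|A_{xy}|<1$ and
\begin{equation*}
\log\big\langle e^{\beta\widetilde J(\si_x,\si_y)}\big\rangle=-\sum_{k\ge1}\frac{(A_{xy})^k}{k}.
\end{equation*}
By the Schur product theorem this matrix is negative semi-definite, and so is its expectation $\beta\Delta_m$. In case (SG), the symmetry of $g$ gives
\begin{equation*}
\beta\Delta_m(x,y)=\E\log\cosh(\beta g)+\frac12\E\log\big(1-\tanh^2(\beta g)\langle\si_x\si_y\rangle^2\big).
\end{equation*}
The first term is constant, and the second is negative semi-definite by the same expansion. For a fixed finite system, $F_\beta\to F_\infty$ uniformly in the marks, which gives the case $\beta=\infty$.
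\end{proof}

\begin{lemma}\label{l.lip}
There is a constant $C_1$ such that $|\bPhi(N)-\bPhi(N')|\le C_1\|N-N'\|$ for all $N,N'$.
\end{lemma}

\begin{proof}
Uniform maximal matchings of a set $S$ and of $S\cup\{x\}$ can be coupled so that they differ by at most two edges. If $|S|$ is odd, match $x$ with the unmatched element. If $|S|$ is even, pick $y$ uniformly in $S\cup\{x\}$, leave $y$ unmatched, and put $x$ in its place when $y\ne x$. Now add one block $B$ to the system. As long as its free half-edges stay unmatched, this changes $\Phi$ by $O(|B|)$, by additivity. Inserting them one at a time in the matching costs at most $2\kappa$ each.
\end{proof}

The next inequality is the interpolation bound of \cite{BGT,Salez}. Its proof uses only additivity and Lemma~\ref{l.edge}, and is given in Appendix~\ref{s.interp}.

\begin{lemma}\label{l.interp}
There is a constant $C_2$ such that, for all $N,N'$,
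\begin{equation*}
\bPhi(N)+\bPhi(N')\le\bPhi(N+N')+C_2\|N+N'\|^{2/3}.
\end{equation*}
\end{lemma}

\begin{lemma}\label{l.Psi}
There is a function $\Psi$ on $\{\rho\ge0:\|\rho\|<\infty\}$ such that $\bPhi(N^n)/n\to\Psi(\rho)$ whenever $\|N^n/n-\rho\|\to0$. It satisfies
\begin{equation*}
\Psi(\rho)+\Psi(\rho')\le2\Psi\Big(\frac{\rho+\rho'}2\Big).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\rho$ be finitely supported and set $a_n=\bPhi(\lfloor n\rho\rfloor)$. By Lemmas~\ref{l.lip} and~\ref{l.interp}, we have $a_n=O(n)$ and $a_{n+k}\ge a_n+a_k-O((n+k)^{2/3})$. For such a sequence $a_n/n$ converges, by the de Bruijn--Erd\H{o}s version of Fekete's lemma \cite{dBE}. By Lemma~\ref{l.lip}, the limit is $C_1$-Lipschitz in $\rho$. It thus extends to all $\rho$ of finite norm, and the first claim follows from Lemma~\ref{l.lip} again. For the second, apply Lemma~\ref{l.interp} to $\lfloor n\rho\rfloor$ and $\lfloor n\rho'\rfloor$ and divide by $2n$.
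\end{proof}

We now return to the enriched free energy \eqref{e.enriched}. Let $(\eta_C)$ be independent uniform signs indexed by the clusters.

\begin{proposition}[Comparison with random signs]\label{p.limit}
For every $h\in\R$, $f_n(h)$ converges in $L^1$ to a constant $f(h)$, which depends on the degrees only through $\nu$. The function $f$ is convex, and
\begin{equation}\label{e.signs}
\frac{f(h)+f(-h)}2\le\lim_{n\to\infty}\frac1n\E F\Big(H_n+h\sum_C\eta_CU_C\Big).
\end{equation}
\end{proposition}

\begin{proof}
\noindent Step 1. We show that the population of clusters converges.

\noindent Let $N^n_B$ be the number of clusters isomorphic to $B$, and let $C(v)$ be the cluster of $v$. Let $o$ be the root of the percolated limit tree. Local convergence gives, in probability,
\begin{equation*}
\frac{|B|N_B^n}n=\frac1n\sum_v(1+d_v)\1_{C(v)\simeq B}\longrightarrow\E\big[(1+d_o)\1_{C(o)\simeq B}\big].
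\end{equation*}
Denote the limit by $|B|\rho_B$. By \eqref{e.subcritical}, $C(o)$ is almost surely finite, so $\|\rho\|=1+\E d_o$. By \eqref{e.degrees}, this is also the limit of $\|N^n\|/n$. Scheff\'e's lemma yields $\|N^n/n-\rho\|=\op(1)$.

\noindent Step 2. We show that $f_n(h)$ converges.

\noindent Let $\mcl B$ contain two copies of each block $B$, one with potential $hU_B$ and one with potential $-hU_B$. Let $\rho^+$ and $\rho^-$ be the population $\rho$ placed on the first and on the second copies. Conditionally on the open edges, the mean of $f_n(h)$ is $\bPhi(N^n)/n$, with $N^n$ placed on the first copies. This is bounded, and it converges in probability to $f(h):=\Psi(\rho^+)$ by Lemma~\ref{l.Psi}.

It remains to check that the conditional variance of $nf_n(h)$ is $O(n)$. Resampling one random mark changes $nf_n(h)$ by at most the supremum norm of the change of that mark, plus $2K|h|$. By the Efron--Stein inequality, the variance due to the marks is $O(n)$. Switching two pairs of the matching changes $\Phi$ by at most $4\kappa$. Exposing the pairs one at a time thus gives a martingale with increments bounded by $4\kappa$, so the variance due to the matching is $O(n)$ too. The limit $f$ is convex because each $f_n$ is.

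\noindent Step 3. We show \eqref{e.signs}.

\noindent Assign each cluster to the first or second copy according to its sign. By Step 1, the law of large numbers and Scheff\'e's lemma, the resulting population divided by $n$ converges in probability, in norm, to $(\rho^++\rho^-)/2$. The right side of \eqref{e.signs} is therefore $\Psi((\rho^++\rho^-)/2)$, and Lemma~\ref{l.Psi} concludes the proof.
\end{proof}

\section{Differentiability of the enriched free energy}\label{s.diff}

On the right side of \eqref{e.signs}, the potentials can be removed one at a time. Since the signs are independent and centered, no first-order term appears.

\begin{theorem}[Differentiability at the origin]\label{t.diff}
Let the potentials be given by \eqref{e.U}. Assume that $\beta<\infty$, or that $\beta=\infty$ and {\rm(Z1)} or {\rm(Z2)} holds. Then $f$ is differentiable at $0$. When $\beta<\infty$, we have for every $h\in\R$
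\begin{equation}\label{e.quadratic}
0\le f(h)-f(0)-hf'(0)\le\beta K^2h^2.
\end{equation}
\end{theorem}

\begin{proof}
Fix $h>0$, condition on the graph and the percolation, and enumerate the clusters. For a cluster $C$, let $H'$ be the sum of $H_n$ and of the terms $h\eta_{C'}U_{C'}$ over the clusters $C'$ that precede $C$. Set
\begin{equation*}
D_C=F(H'+hU_C)+F(H'-hU_C)-2F(H').
\end{equation*}
The sign $\eta_C$ is independent of $H'$ and $U_C$. Writing the right side of \eqref{e.signs} as a telescoping sum, we obtain
\begin{equation}\label{e.telescope}
f(h)+f(-h)-2f(0)\le\lim_{n\to\infty}\frac1n\E\sum_CD_C.
\end{equation}
There are at most $n$ clusters, and $D_C=0$ unless $C$ is a copy of $T$.

\noindent Step 1. We treat the case $\beta<\infty$.

\noindent Let $\langle\cdot\rangle$ be the Gibbs average for $H'$. Hoeffding's lemma gives
\begin{equation}\label{e.hoeffding}
D_C=\frac1\beta\log\big(\langle e^{\beta hU_C}\rangle\langle e^{-\beta hU_C}\rangle\big)\le\frac{\beta h^2}4(\max U_C-\min U_C)^2.
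\end{equation}
Thus $f(h)+f(-h)-2f(0)\le\beta K^2h^2$. Since $f$ is convex, its two one-sided derivatives at $0$ agree. The two quantities $f(\pm h)-f(0)\mp hf'(0)$ are nonnegative and their sum is at most $\beta K^2h^2$, which proves \eqref{e.quadratic}.

\noindent Step 2. We treat the case $\beta=\infty$ under (Z1).

\noindent We use an isolation argument in the style of \cite{MVV}. Let
\begin{equation*}
\omega(t)=\max_{a\ne a'}\sup_{x\in\R}\P\big(|b_v(a)-b_v(a')-x|\le t\big).
\end{equation*}
A continuous distribution function is uniformly continuous, so $\omega(t)\to0$ as $t\downarrow0$. Let $C$ be a copy of $T$. For a configuration $\tau$ on $C$, let $M(\tau)$ be the maximum of $H'$ over the configurations that extend $\tau$. Then
\begin{equation*}
F(H'\pm hU_C)=\max_\tau\{M(\tau)\pm hU_C(\tau)\}.
\end{equation*}
The potentials of the other clusters do not involve the marks of $C$. Therefore $M(\tau)-\sum_{v\in C}b_v(\tau_v)$ does not depend on $(b_v)_{v\in C}$. Let $\tau\ne\tau'$ be such that $M(\tau)$ and $M(\tau')$ are finite, and choose $v$ with $\tau_v\ne\tau'_v$. Conditioning on everything except $b_v$, we get
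\begin{equation*}
\P\big(|M(\tau)-M(\tau')|\le2Kh\big)\le\omega(2Kh).
\end{equation*}
If none of these events occurs, the maximizer of $M$ also maximizes $M+hU_C$ and $M-hU_C$, and so $D_C=0$. In all cases $D_C\le2Kh$. It follows from \eqref{e.telescope} that
\begin{equation*}
f(h)+f(-h)-2f(0)\le2Kh\,|\Omega|^{2K}\omega(2Kh)=o(h),
\end{equation*}
and convexity again gives differentiability at $0$.

\noindent Step 3. We treat the case $\beta=\infty$ under (Z2).

\noindent Now $M$ and $U_C$ are invariant under the exchange of the two spin values, so we regard $\tau$ as defined up to this exchange. Since $C$ is connected, for two distinct classes $\tau,\tau'$ there is an edge $e$ of $C$ that is cut in exactly one of them. Then $M(\tau)-M(\tau')$ is equal to $\pm g_e$ or $\pm2g_e$, plus a quantity that does not depend on $g_e$. Step 2 applies with $\omega(t)=\sup_x\P(|g-x|\le t)$.
\end{proof}

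\section{Uniqueness of local limits}\label{s.unique}

In this section we work under the assumptions of Theorem~\ref{t.positive} or of Theorem~\ref{t.zero}. Let $\ph$ be a test function of radius $r$ with $|\ph|\le1$. Let $p_T$ be the probability that the ball of radius $r$ at the root of the limit tree has type $T$. For each $T$ with $p_T>0$, we denote by $f_T$ the limit of the enriched free energy built from \eqref{e.U}. The local limit will be given by
\begin{equation}\label{e.mu}
\mu_\beta(\ph)=\sum_T\frac{f_T'(0)}{\theta_T}.
\end{equation}
We first transfer Theorem~\ref{t.diff} to $P_n$. This does not require the convergence of $P_n(h\ph)$ for $h\ne0$.

\begin{proposition}\label{p.gateaux}
The term of index $T$ in \eqref{e.mu} is at most $p_T$ in absolute value. For every $\delta>0$ there is $h_0>0$ such that, for each $h\in[-h_0,h_0]$,
\begin{equation}\label{e.gateaux}
P_n(h\ph)-P_n(0)\le h\mu_\beta(\ph)+\delta|h|+\op(1).
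\end{equation}
If $\beta<\infty$ and $\nu$ has finite support, then \eqref{e.gateaux} holds for every $h\in\R$ with $\delta|h|$ replaced by $C\beta h^2$, where $C$ depends only on $\nu$ and $r$.
\end{proposition}

\begin{proof}
We have $s_n=\op(1)$ and $P_n(0)=f_n(0)$, and convergence in $L^1$ passes to conditional expectations. Lemma~\ref{l.jensen} and Proposition~\ref{p.limit} therefore give
\begin{equation}\label{e.oneT}
P_n(h\ph_T)-P_n(0)\le f_T(h/\theta_T)-f_T(0)+\op(1).
\end{equation}
The left side is at least $-|h|p_T-\op(1)$. Letting $h\to0$ from both sides, we get $|f_T'(0)|\le\theta_Tp_T$.

Choose types $T_1,\dots,T_m$ of total probability $1-\gamma$, with $\gamma\le\delta/3$. By the Lipschitz property and the convexity of $F$,
\begin{equation*}
P_n(h\ph)\le\frac1m\sum_{i=1}^mP_n(mh\ph_{T_i})+\gamma|h|+\op(1).
\end{equation*}
Together with \eqref{e.oneT}, this yields
\begin{equation*}
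P_n(h\ph)-P_n(0)\le\frac1m\sum_{i=1}^m\Big(f_{T_i}\Big(\frac{mh}{\theta_{T_i}}\Big)-f_{T_i}(0)\Big)+\gamma|h|+\op(1).
\end{equation*}
By Theorem~\ref{t.diff}, the average on the right is at most $h\mu_\beta(\ph)+\gamma|h|+o(|h|)$, which proves \eqref{e.gateaux}. If $\nu$ has finite support, there are finitely many types. We then take $\gamma=0$ and use \eqref{e.quadratic}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t.positive} and~\ref{t.zero}]
By scaling, it is enough to consider test functions with $|\ph|\le1$.

\noindent Step 1. We apply the envelope argument.

\noindent Let $S_\pm$ be the set of $\si$ such that $\pm(L_n(\ph,\si)-\mu_\beta(\ph))>\delta$. Write $F(H_n;S_\pm)$ for the free energy with the sum, or the maximum, restricted to $S_\pm$; it may be $-\infty$. For every $h>0$,
\begin{equation*}
\frac1nF(H_n;S_\pm)\pm h\mu_\beta(\ph)+h\delta\le P_n(\pm h\ph).
\end{equation*}
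Fix $h>0$ for which \eqref{e.gateaux} holds at $\pm h$ with $\delta/4$ in place of $\delta$. With probability tending to one,
\begin{equation*}
F(H_n;S_\pm)\le F(H_n)-nh\delta/2.
\end{equation*}
For $\beta=\infty$, this is the implication in Theorem~\ref{t.zero}. For $\beta<\infty$, it reads $\mcl G_n(S_\pm)\le e^{-\beta nh\delta/2}$, which gives \eqref{e.main}.

The deficit of $\pi_n$ in \eqref{e.gibbs} is $\beta^{-1}\mathrm{KL}(\pi_n\,|\,\mcl G_n)$, where $\mathrm{KL}$ is the relative entropy. The last assertion of Theorem~\ref{t.positive} thus follows from \eqref{e.main} and the entropy inequality
\begin{equation*}
\pi_n(S)\log\frac1{\mcl G_n(S)}\le\mathrm{KL}(\pi_n\,|\,\mcl G_n)+\log2.
\end{equation*}

\noindent Step 2. We show that $\mu_\beta$ is a probability measure.

\noindent By Step 1, $\mu_\beta(\ph)$ is the limit in probability of $L_n(\ph,\si)$, where $\si$ is a Gibbs sample or a maximizer. So $\mu_\beta$ is linear and positive, $\mu_\beta(1)=1$, and $\mu_\beta(\ph)$ does not depend on the radius assigned to $\ph$. The local convergence of the marked graph gives
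\begin{equation}\label{e.domination}
|\mu_\beta(\ph)|\le\E\max_\si|\ph(\mathbb T,o,\si)|,
\end{equation}
where $(\mathbb T,o)$ is the marked limit tree. The maximum is over finitely many configurations on a ball. If $\ph_k\downarrow0$ are test functions of radius $r$, then $\mu_\beta(\ph_k)\to0$ by dominated convergence. Hence $\mu_\beta$ defines a probability measure on decorated balls of each radius, supported on trees. These measures are consistent, and Kolmogorov's extension theorem completes the proof.
\end{proof}

\section{Absence of first-order phase transitions}\label{s.C1}

Let the interaction be of kind (HC), (P) or (SG). For $\beta\in(0,\infty)$ and $x\in\R^\Omega$, Proposition~\ref{p.limit} applied with the fields $b_v+x/\beta$ shows that
\begin{equation*}
p(\beta,x)=\lim_{n\to\infty}\frac1n\log\sum_\si\exp\Big(\beta H_n(\si)+\sum_vx(\si_v)\Big)
\end{equation*}
exists in probability. It is a convex function of $(\beta,x)$.

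\begin{theorem}[No first-order transition]\label{t.C1}
The function $p$ is continuously differentiable on $(0,\infty)\times\R^\Omega$. If $\nu$ has finite support and the random variables $b_v$ and $g$ are bounded, then $\nabla p$ is Lipschitz.
\end{theorem}

\begin{proof}
Fix a point $z=(\beta,x)$ and a direction $w=(s,y)$, and let $\mu$ be the local limit at $z$. On configurations of finite energy, we have $sH_n(\si)+\sum_vy(\si_v)=nL_n(\chi,\si)$, where
\begin{equation*}
\chi(G_n,v,\si)=sb_v(\si_v)+y(\si_v)+\frac s2\sum_{e=vv'}J_e(\si_v,\si_{v'}).
\end{equation*}
The last sum has one term for each half-edge at $v$, and is omitted in case (HC). Let $Y_v=\max_\si|\chi(G_n,v,\si)|$. Then $\chi^M=\chi\1_{Y_v\le M}$ is a test function, and
\begin{equation*}
\max_\si|L_n(\chi,\si)-L_n(\chi^M,\si)|\le\frac1{Mn}\sum_vY_v^2.
\end{equation*}
By \eqref{e.degrees} and Markov's inequality, the right side is at most $C/M$ with probability at least $1/2$, for some $C$ independent of $n$ and $M$. Since $p$ is deterministic, Proposition~\ref{p.gateaux} gives, for every $\delta>0$ and all small $|h|$,
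\begin{equation*}
p(z+hw)-p(z)\le h\mu(\chi^M)+(\delta+C/M)|h|.
\end{equation*}
We add the bounds for $h$ and $-h$. As $\delta$ and $M$ are arbitrary, $p(z+hw)+p(z-hw)-2p(z)=o(|h|)$. So the convex function $p$ has two-sided directional derivatives everywhere, and it is continuously differentiable \cite[Theorem~25.2 and Corollary~25.5.1]{Rock}.

In the bounded case, $|\chi|\le C|w|$ at the vertices whose degree is in the support of $\nu$. The other vertices contribute $o(1)$ to $L_n(\chi,\si)$, by \eqref{e.degrees}. The last assertion of Proposition~\ref{p.gateaux}, used at $h/\beta$, then gives
\begin{equation*}
p(z+w)-p(z)-\nabla p(z)\cdot w\le C'|w|^2,
\end{equation*}
with $C'$ independent of $z$. Both $p$ and $C'|\cdot|^2-p$ are thus convex, so $\nabla p$ is Lipschitz.
\end{proof}

For unweighted independent sets, the absence of a jump means that every density below the maximal one is reached by the hard-core model. Let $i_k$ be the number of independent sets of size $k$ in $G_n$. Let $\alpha_*$ be the limit of the independence ratio, which exists by Proposition~\ref{p.limit} with $\beta=\infty$. We set
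\begin{equation*}
q(t)=\lim_{n\to\infty}\frac1n\log\sum_ki_ke^{tk},\qquad s(\alpha)=\inf_{t\in\R}\{q(t)-t\alpha\}.
\end{equation*}

\begin{corollary}[Independent sets of prescribed size]\label{c.micro}
The limit density $q'$ is $\frac14$-Lipschitz, and $s(\alpha)+2\alpha^2$ is concave on $(0,\alpha_*)$. Let $\alpha\in(0,\alpha_*)$ and $k=\lfloor\alpha n\rfloor$. Then there is $t$ with $q'(t)=\alpha$, we have $n^{-1}\log i_k\to s(\alpha)$ in probability, and a uniform independent set of size $k$ converges locally in probability to the local limit of the hard-core model with fugacity $e^t$.
\end{corollary}

\begin{proof}
Take $\beta=1$, $b_v(0)=0$ and $b_v(1)=t$. We use \eqref{e.enriched} with $\eps=0$, so that the clusters are single vertices, and with $U_{\{v\}}=\si_v$. Then $f(h)=q(t+h)$. The inequalities \eqref{e.telescope} and \eqref{e.hoeffding} hold for any bounded potentials, and give $q(t+h)+q(t-h)-2q(t)\le h^2/4$. So $q'$ is $\frac14$-Lipschitz, and the concavity statement follows by convex duality. We have $0\le q(t)\le\log(1+e^t)$ for all $t$, and $t\alpha_*\le q(t)\le t\alpha_*+\log2$ for $t\ge0$. Hence the continuous function $q'$ takes every value in $(0,\alpha_*)$.

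The bound $\log i_k\le ns(\alpha)+\op(n)$ is immediate. For the converse, let $\alpha'=q'(t')\in(\alpha,\alpha_*)$ be close to $\alpha$. By Theorem~\ref{t.positive}, at fugacity $e^{t'}$ at least half of the partition function comes from sets of size $\alpha'n+\op(n)$. So some $k'=\alpha'n+\op(n)$ satisfies $\log i_{k'}\ge ns(\alpha')-\op(n)$. Subsets of independent sets are independent, so $i_k\ge i_{k'}/\binom n{k'-k}$ when $k'\ge k$. Letting $\alpha'\downarrow\alpha$ and using the continuity of $s$, we obtain $\log i_k\ge ns(\alpha)-\op(n)$.

Since $s(\alpha)+t\alpha=q(t)$, the uniform measure on independent sets of size $k$ attains the maximum in \eqref{e.gibbs} up to $\op(n)$. Theorem~\ref{t.positive} applies to it.
\end{proof}

\section{Uniqueness of the zero-temperature limit}\label{s.cooling}

When the marks have atoms, ground states can have different local statistics. We show that cooling still selects a single limit. The reason is that \eqref{e.quadratic} becomes uniform in $\beta$ after rescaling.

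\begin{theorem}[Convergence under cooling]\label{t.cooling}
Let the interaction be of kind {\rm(HC)}, {\rm(P)} or {\rm(SG)}. There is a probability measure $\mu_*$ such that $\mu_\beta(\ph)\to\mu_*(\ph)$ as $\beta\to\infty$, for every test function $\ph$.
\end{theorem}

\begin{proof}
Fix $\ph$ with $|\ph|\le1$ and a type $T$, and write $f_{T,\beta}$ to display the dependence on $\beta$. Let $e_*$ be the limit of $n^{-1}\max H_n$, and set
\begin{equation*}
\Lambda_\beta(h)=\beta\big(f_{T,\beta}(h/\beta)-e_*\big)=\lim_{n\to\infty}\frac1n\E\log\sum_\si e^{\beta(H_n(\si)-\max H_n)+hU(\si)}.
\end{equation*}
This is nonincreasing in $\beta$, and it is at least $-|h|$ because $|U|\le n$. So it converges as $\beta\to\infty$. By \eqref{e.quadratic}, for every $h>0$,
\begin{equation*}
\Big|f_{T,\beta}'(0)-\frac{\Lambda_\beta(h)-\Lambda_\beta(0)}h\Big|\le K^2h.
\end{equation*}
Letting $\beta\to\infty$ and then $h\to0$, we see that $f_{T,\beta}'(0)$ converges. The terms of \eqref{e.mu} are bounded by $p_T$, so $\mu_\beta(\ph)$ converges. The limit satisfies \eqref{e.domination}, and is therefore a probability measure by Step 2 of the proof of Theorems~\ref{t.positive} and~\ref{t.zero}.
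\end{proof}

\appendix

\section{The interpolation inequality for blocks}\label{s.interp}

The argument below is that of \cite{Salez}, in the notation of Section~\ref{s.concave}. Huang \cite{Huang} observed that it does not need $\Phi$ to be invariant under graph isomorphisms.

\begin{proof}[Proof of Lemma~\ref{l.interp}]
Let $S_1$ and $S_2$ be the sets of free half-edges of the populations $N$ and $N'$. By the coupling in the proof of Lemma~\ref{l.lip}, keeping one prescribed half-edge unmatched changes each term by $O(\kappa)$. We may thus assume that $|S_1|$ and $|S_2|$ are even, and that $M=|S_1|+|S_2|$ is positive.

\noindent Step 1. We compare an internal edge with a crossing edge.

\noindent Let $\Gamma(a,b,c)$ be the average of $\Phi$ over the matchings with $a$ edges inside $S_1$, $b$ edges inside $S_2$ and $c$ edges across. Adding a uniform edge of a given kind to a uniform such matching produces a uniform matching with the new counts. The set of feasible triples is closed under decreasing a coordinate, so $\Gamma$ is $\kappa$-Lipschitz for the $\ell^1$ distance. We extend it to a $\kappa$-Lipschitz function on $\mathbb Z^3$.

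Suppose that $(a,b,c)$ leaves at least $\ell\ge2$ half-edges unmatched on each side. We apply \eqref{e.cnd} with $z$ the difference of the uniform measures on these two sets. Removing the diagonal terms changes the average of $\Delta_m$ within one side by at most $2\kappa/\ell$. Hence
\begin{equation}\label{e.onestep}
\frac{\Gamma(a+1,b,c)+\Gamma(a,b+1,c)}2\le\Gamma(a,b,c+1)+\frac{2\kappa}\ell.
\end{equation}

\noindent Step 2. We iterate this comparison.

\noindent Let $(a,b,c)$ be the counts of a perfect matching of $S_1\cup S_2$. Set $\ell=\lceil M^{2/3}\rceil+1$ and $k=\max(c-2\ell,0)$. With $X_i$ a binomial random variable of parameters $i$ and $1/2$, define
\begin{equation*}
\gamma_j=\E\,\Gamma\big(a+X_{k-j},\,b+k-j-X_{k-j},\,j\big),\qquad0\le j\le k.
\end{equation*}
Let $j<k$ and $i=k-j-1$. The triple $(a+X_i,b+i-X_i,j)$ leaves at least $2\ell-|2X_i-i|$ half-edges unmatched on each side. By Hoeffding's inequality, this is at least $\ell$ outside an event of probability at most $2e^{-\ell^2/(2M)}$. Using \eqref{e.onestep} off this event and the Lipschitz bound on it, we get
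\begin{equation*}
\gamma_j-\gamma_{j+1}\le\frac{2\kappa}\ell+4\kappa e^{-\ell^2/(2M)}.
\end{equation*}
The Lipschitz bound also gives
\begin{equation*}
|\gamma_k-\Gamma(a,b,c)|\le2\kappa\ell,\qquad\Big|\gamma_0-\Gamma\Big(\frac{|S_1|}2,\frac{|S_2|}2,0\Big)\Big|\le\kappa(2\ell+\sqrt M).
\end{equation*}
By additivity, $\Gamma(|S_1|/2,|S_2|/2,0)=\bPhi(N)+\bPhi(N')$. Summing over $j$, we conclude that
\begin{equation*}
\bPhi(N)+\bPhi(N')\le\Gamma(a,b,c)+O(\kappa M^{2/3}).
\end{equation*}
Averaging over the counts of a uniform perfect matching turns $\Gamma(a,b,c)$ into $\bPhi(N+N')$.
\end{proof}

\end{document}
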